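\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{problem}[thm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\SDiff}{SDiff}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[On Shnirelman's two-point conjecture in 2D]{On Shnirelman's two-point conjecture in 2D: Singular vortices and configurations that no Euler flow reaches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 58D05, 76B03}
\keywords{two-point problem, area-preserving diffeomorphisms, exponential map, steady flows, Parker's problem}

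\begin{abstract}
We prove that the two-point problem for a two-dimensional ideal fluid can have no classical solution. After a smooth change of the metric of the square $[0,1]^2$ inside an arbitrarily small disc, we construct a smooth area-preserving diffeomorphism, isotopic to the identity, which is not reached by any $C^1$ solution of the Euler equations, minimizing or not. The same holds for a suitable metric on every compact oriented surface with nonempty boundary and negative Euler characteristic. Thus the $L^2$ exponential map need not be surjective in dimension two. For the Euclidean metric we find analytic domains carrying flows, of any prescribed finite smoothness, whose homotopy class contains no Euler flow. In each case the target is the time-$\pi$ map of a steady vortex with unbounded vorticity, and any competing solution would have to coincide with this vortex.
\end{abstract}
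\maketitle

\section{Introduction}

Let an ideal fluid fill a compact, connected, oriented Riemannian surface $(M,g)$ with area form $\mu$ and outer normal $\hat n$. In the \emph{Eulerian} description the unknowns are the velocity $v$ and the pressure $p$, which solve
\begin{equation}\label{eq:Euler}
\begin{cases}
\partial_tv+\nabla_vv=-\nabla p,\\
\diverg v=0,\\
\langle v,\hat n\rangle=0\quad\text{on }\partial M.
\end{cases}
\end{equation}
In the \emph{Lagrangian} description the unknown is the flow $\varphi_t$ of $v$. It is a path in the group $\SDiff(M)$ of area-preserving diffeomorphisms, whose elements are the \emph{configurations} of the fluid. By an \emph{Euler flow} we always mean the flow of a solution $v\in C^1([0,T]\times M)$ of \eqref{eq:Euler}. Arnold \cite{Arnold} identified these paths with the geodesics of the $L^2$ metric, which suggests prescribing their two ends.

\begin{problem}\label{problem}
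Suppose that $f\in\SDiff(M)$ is joined to the identity by a smooth path of configurations. Is there an Euler flow with $\varphi_T=f$?
\end{problem}

The value of $T$ is irrelevant, by scaling. Ebin and Marsden \cite{EM} gave a positive answer for $f$ close to the identity in $H^s$, $s>2$. In higher dimension, Shnirelman \cite{Sh85,Sh94} found configurations that are reached by no \emph{shortest} path, and Brenier \cite{Br89} restored the existence of minimizers in a class of generalized flows. Problem \ref{problem} is of a different nature, since every critical point of the action is allowed, whatever its energy.

\subsection{The two-point conjecture on surfaces}

In dimension two there are good reasons to expect a positive answer. Solutions exist for all times, so the exponential map $\exp\colon v(0)\mapsto\varphi_1$ is defined everywhere. In finite dimensions this would imply surjectivity, by the Hopf--Rinow theorem. Moreover $\exp$ is a Fredholm map of index zero \cite{EMP,BMP}. Further global properties are proved in \cite{Sh05,MP}, and on the flat torus an Euler flow is as regular as its endpoints \cite{Heslin}.

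\begin{conjecture}[Shnirelman's two-point conjecture]\label{conj}
Problem \ref{problem} always has a solution.
\end{conjecture}

For compact Riemannian surfaces the question is the Surjectivity Problem of Khesin, Misio{\l}ek and Shnirelman \cite[Problem 8(i)]{KMS}; see also \cite[Remark 2.8]{DE}. Schiffer and Zizza state it for the Euclidean square \cite[Conjecture 2.2]{SZ}, where they join the identity to every configuration by non-smooth flows of controlled length. Drivas, Heslin and Misio{\l}ek \cite{DHM} call it the weak hydrodynamical Hopf--Rinow problem, and reduce its minimizing version on the flat torus to a metric criterion.

We show that Conjecture \ref{conj} is false in general.

\begin{thm}[An unreachable configuration]\label{thm:main}
Let $M=[0,1]^2$ and let $D$ be a closed round disc in its interior. There exist
\begin{itemize}
\item a smooth metric $g$ on $M$, Euclidean outside $D$, whose area form is the Lebesgue measure, and
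\item a smooth $f\in\SDiff(M)$, joined to the identity by a smooth path of configurations supported in $D$,
\end{itemize}
such that no Euler flow of $(M,g)$ reaches $f$.

Likewise, every smooth compact connected oriented surface with nonempty boundary and negative Euler characteristic has a smooth metric for which Problem \ref{problem} has no solution for some smooth $f$.
\end{thm}

Solutions of class $H^s$, $s>2$, are $C^1$. Hence on these surfaces $\exp$ does not map onto the identity component of the group of $H^s$ configurations, for any $s>2$.

The obstruction is not created by curvature. It is already present in the Euclidean plane once the homotopy class of the path is prescribed.

\begin{thm}[The Euclidean case]\label{thm:flat}
For every integer $N\ge1$ there exist a compact simply connected domain $M\subset\R^2$ with real-analytic boundary and a path of area-preserving $C^N$ diffeomorphisms of $M$, starting at the identity, which is not homotopic with fixed endpoints to any Euler flow of the Euclidean metric.
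\end{thm}

If $t$ is read as a height and $(v,1)$ as a magnetic field, then \eqref{eq:Euler} is the equilibrium equation of reduced magnetohydrodynamics, and the homotopy class records the braiding of the field lines. Parker \cite{Parker} predicted that a smoothly braided field tied to two plates need not admit a smooth equilibrium with the same topology. This has long been debated, see \cite{vB,NB,ZHQB}. Theorem \ref{thm:flat} gives examples in the reduced model, with any finite degree of smoothness. The singularity behind them is a line, not a sheet.

We stress what is not proved. Theorem \ref{thm:main} uses a curved metric, and Theorem \ref{thm:flat} says nothing about the other homotopy classes. We therefore do not decide the conjecture for the Euclidean square itself, nor for closed surfaces.

\subsection{Plan of the paper}
Section \ref{sec:ideas} explains the mechanism. Section \ref{sec:prelim} defines singular vortices and proves an inequality satisfied by every Euler flow with the same endpoints as such a vortex. In Section \ref{sec:blocks} we build the vortex used for Theorem \ref{thm:main}, and in Section \ref{sec:flat} its Euclidean counterpart. Section \ref{sec:proof} concludes the proofs. Appendix \ref{app} provides background metrics on surfaces of arbitrary topology.

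\section{Dynamics of a singular vortex}\label{sec:ideas}

This section is informal and is not used in the proofs.

\subsection{Strategy of proof}
Consider a planar flow which is very thin in the $y$ direction, with pressure close to $x^2/2$. Then $\ddot x\approx-x$. Setting $V=-\dot x$, the point $(x,V)$ rotates at unit speed, and the vorticity is $\omega\approx\partial V/\partial y$. In a steady flow $\partial y/\partial V$ is therefore a function of $x^2+V^2$. We choose one that vanishes at the origin:
\[
y=x^2V+\tfrac13V^3,\qquad \omega=\frac1{x^2+V^2}.
\]
The velocity now behaves like $y^{1/3}$ on the line $x=0$. Nevertheless the time-$\pi$ map is $(x,y)\mapsto(-x,-y)$. The singularity cannot be seen in the final configuration.

The proof has three ingredients.
\begin{itemize}
\item \textbf{An exact vortex.} We turn this picture into an exact steady solution $u$ whose time-$\pi$ map $f$ is regular.
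\item \textbf{A virial identity.} Let $v$ be any solution reaching $f$, and let $w=v-u$. Testing the equations with a field of constant divergence shows that a quadratic form in $w$ plus a linear form in $w$ is nonpositive. No minimality is needed.
\item \textbf{Counting crossings.} Seen from the vortex, each particle of $v$ describes a loop, and the linear form is the mean weighted area of these loops. A constant weight contributes nothing, up to an error coming from the handles of $M$. The remaining weight is controlled by counting how often two particles lie on the same vertical line. The quadratic form is strictly larger, and so $w=0$.
\end{itemize}

\subsection{Related ideas and open problems}
The virial identity is a relative version of the star-shapedness argument of Knops and Stuart in elasticity \cite{KS}. For $u=0$ it says that only the fluid at rest realizes the trivial braid; statements of this kind are due to Ng and Bhattacharjee \cite{NB} and, for force-free fields, to Aly \cite{Aly}. The vanishing of the mean area is the vanishing of the Calabi invariant \cite{Calabi}. The comparison of trajectories one at a time, and the critical role of the half turn, come from \cite{Br89}. The use of $V$ as a coordinate is familiar from hydrostatic flows, see for instance \cite{Br99}. Metrics on a disc for which a given rotation is steady were described by Preston \cite{Preston}.

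Besides the cases excluded above, we leave two questions open. Can the unreachable configurations have nonempty interior? Can one take $N=\infty$ in Theorem \ref{thm:flat}?

\section{Preliminaries}\label{sec:prelim}

\subsection*{General notation}
\begin{itemize}
\item From now on $T=\pi$ and $\partial M\neq\emptyset$. We write $\iint F$ for $\int_0^\pi\!\int_MF\,\mu\,dt$, and $\iint_UF$ when $M$ is replaced by $U$.
\item $\zeta=\xi+i\eta=re^{i\theta}$ is a point of $\CC$, and $I=r^4/4$. Thus
\[
dI\wedge d\theta=r^2d\xi\wedge d\eta,\qquad I\partial_I=\tfrac14r\partial_r .
\]
\item $\Lie$ is the Lie derivative, and $v^\flat=g(v,\cdot)$.
\item $O(r^\infty)$ denotes a smooth quantity vanishing to infinite order at $\zeta=0$. We write $F=O_1(r^d)$ if $|F|+|r\partial_rF|\le Cr^d$.
\item $\chi\colon\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}
We use the following standard consequences of \cite{Smale,Moser}. Two smooth closed discs of equal area are related by an area-preserving diffeomorphism, which may be taken to extend a given one near the boundary. Any two smooth configurations of a closed disc are joined by a smooth path, and the same holds among configurations supported in the interior.

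\subsection{Singular charts and vortices}

\begin{definition}
A \emph{singular chart} is a smooth odd map $\zeta\mapsto(X,Y)$, defined near $0$, such that
\begin{equation}\label{eq:chart}
X=\xi+O(r^5),\qquad Y=\xi^2\eta+\tfrac13\eta^3+O(r^7),
\end{equation}
and $dX\wedge dY=J\,dI\wedge d\theta$ with $J$ smooth and $J(0)=1$.
\end{definition}

\begin{lemma}\label{lem:chart}
Near $0$, a singular chart is a homeomorphism onto an open set, and a diffeomorphism away from $0$. If $F$ is smooth in $\zeta$ and $F=O(r^d)$ with $d>3j$, then $F$ is a $C^j$ function of $(X,Y)$ whose derivatives up to order $j$ vanish at the origin. A tensor with coefficients $O(r^\infty)$ is smooth in $(X,Y)$ and vanishes at the origin.
\end{lemma}

\begin{proof}
In the coordinates $(X,\eta)$ we have $\partial Y/\partial\eta=r^2J/X_\xi$, which is positive off the origin. This gives the first claim. The fields $r^2\partial_X$ and $r^2\partial_Y$ are smooth in $\zeta$, so each derivative in $X$ or $Y$ lowers the order of vanishing by at most three. This gives the other two.
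\end{proof}

\begin{definition}\label{def:vortex}
A \emph{vortex} on $(M,g)$ consists of the following data.
\begin{enumerate}
\item A disc $D=\{r\le r_*\}\subset M$ with centre $o$ and coordinate $\zeta$, on which $\mu=dI\wedge d\theta$. The coordinate is smooth on $D\setminus\{o\}$, and some smooth chart of $M$ at $o$ is a singular chart as a function of $\zeta$.
\item A field $Z$, smooth on $M\setminus\{o\}$, with $\diverg Z=1$, $Z=I\partial_I$ on $D$, and $\langle Z,\hat n\rangle\ge0$ on $\partial M$.
\item A field $u=\Omega(r)\partial_\theta$ with $u^\flat=\Gamma(r)\,d\theta+dq$, where $\Omega,\Gamma,q$ are smooth in $\zeta$, $\Omega=1+O(r^4)$ and $\Gamma=\frac12r^2+O(r^6)$.
\end{enumerate}
Either $D=M$, or $D$ lies in the interior of $M$ and $\Omega,\Gamma,q$ vanish near $\partial D$ and are extended by zero.
\end{definition}

Since $\iota_udu^\flat=-\Omega\,d\Gamma$ is exact, $u$ is a steady solution of \eqref{eq:Euler} away from $o$. Its vorticity is $\partial_I\Gamma\sim r^{-2}$, so \emph{$u$ is not of class $C^1$ on $M$}. Its flow $\phi_t(\zeta)=e^{it\Omega}\zeta$ consists of homeomorphisms of $M$. We set
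\[
Z_t=(\phi_t)_*Z=Z+t(Z\Omega)\partial_\theta,\qquad\lambda_t=\iota_{Z_t}\mu,\qquad\lambda=\lambda_0,
\]
\[
G_t=\Lie_{Z_t}g+g,\qquad k=\Gamma+Z\Gamma .
\]
Then $d\lambda_t=\mu$, $\lambda_t\ge0$ on $\partial M$, and $\lambda=I\,d\theta$ on $D$. By \eqref{eq:chart}, both $Z_tX-\frac14X$ and $Z_tY-\frac34Y$ are $O(r^5)$. Lemma \ref{lem:chart} shows that $Z_t$ is $C^1$ on all of $M$.

If $F$ is smooth in $\zeta$, then $|dF|_g=O(r^{-2})$ is $\mu$-integrable, so $F$ is of class $W^{1,1}$ near $o$. This justifies the integrations by parts below.

\begin{definition}
A \emph{competitor} of a vortex is an Euler flow $\varphi_t$ with $\varphi_\pi=\phi_\pi$ such that, for each $a\in\partial M$, the paths $\varphi_t(a)$ and $\phi_t(a)$ are homotopic in $\partial M$ with fixed endpoints. We write $v$ for its velocity, $w=v-u$ and $f=\varphi_\pi$.
\end{definition}

\subsection{Two integral identities}

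\begin{lemma}[Virial identity]\label{lem:virial}
Every competitor satisfies
\[
\iint\Big(\tfrac12G_t(w,w)+k\,d\theta(w)\Big)=-\frac12\int_0^\pi\!\!\int_{\partial M}|w|^2\lambda_t\,dt\le0 .
\]
\end{lemma}

\begin{proof}
We compute $P=\big[\int_M\langle v,Z_t\rangle\mu\big]_{t=0}^{t=\pi}$ in two ways. Testing \eqref{eq:Euler} with $Z_t$ gives
\begin{equation}\label{eq:P1}
P=\iint\big(\langle v,\partial_tZ_t+\nabla_vZ_t\rangle+p\big)-\int_0^\pi\!\!\int_{\partial M}p\,\lambda_t\,dt .
\end{equation}
On the other hand, \eqref{eq:Euler} implies $\frac{d}{dt}\varphi_t^*v^\flat=\varphi_t^*d(\frac12|v|^2-p)$. Hence
\[
f^*v^\flat(\pi)-v^\flat(0)=dS,\qquad S=\int_0^\pi\big(\tfrac12|v|^2-p\big)\circ\varphi_t\,dt .
\]
Since $Z_\pi=f_*Z$, we obtain
\begin{equation}\label{eq:P2}
P=\int_MdS(Z)\,\mu=\int_{\partial M}S\lambda-\iint\big(\tfrac12|v|^2-p\big).
\end{equation}
The tangential part of \eqref{eq:Euler} says that $v^\flat-(\frac12|v|^2+p)\,dt$ is closed on $[0,\pi]\times\partial M$. Its integral along $(t,\varphi_t(a))$ is $S(a)$. Integrating instead along the homotopic path $(t,\phi_t(a))$, we find
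\[
S(a)=\int_0^\pi\big(\tfrac12|u|^2-\tfrac12|w|^2-p\big)(t,\phi_t(a))\,dt,\qquad a\in\partial M .
\]
Insert this in \eqref{eq:P2} and compare with \eqref{eq:P1}. The pressure cancels, leaving
\begin{equation}\label{eq:P3}
\iint\Big(\tfrac12G_t(v,v)+\langle v,\partial_tZ_t\rangle\Big)=\frac12\int_0^\pi\!\!\int_{\partial M}\big(|u|^2-|w|^2\big)\lambda_t\,dt .
\end{equation}
Now $\partial_tZ_t=[Z_t,u]$ and $v=u+w$, so the integrand on the left equals
\[
\tfrac12G_t(w,w)+(\Lie_{Z_t}u^\flat+u^\flat)(w)+\tfrac12\diverg(|u|^2Z_t).
\]
The last term cancels the term $|u|^2$ on the right of \eqref{eq:P3}. Finally
\[
\Lie_{Z_t}u^\flat+u^\flat=k\,d\theta+t\,\Gamma\,d(Z\Omega)+d(Z_tq+q).
\]
The last two forms are exact, so they integrate to zero against $w$.
\end{proof}

\begin{lemma}[Mean area]\label{lem:calabi}
Every competitor satisfies
\[
\Big|\iint\lambda(w)\Big|\le C\iint_{M\setminus D}|w|^2 .
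\]
The constant depends only on the metric on $M\setminus D$, is unchanged when the metric is multiplied by a constant, and is zero if $M$ has genus zero.
\end{lemma}

\begin{proof}
Choose closed forms $\beta_j$, supported in the interior of $M\setminus D$, whose classes form a basis of the kernel of $H^1(M)\to H^1(\partial M)$. In genus zero there are none. We can write
\[
\iota_u\mu=-d\psi,\qquad\iota_w\mu=-dh+\sum_jc_j(t)\beta_j,
\]
with $\psi$ and $h(t)$ locally constant on $\partial M$. The matrix $(\int\beta_i\wedge\beta_j)$ is invertible, and $\int_M\beta_i(w)\mu=\sum_jc_j\int\beta_i\wedge\beta_j$. Thus $|c_j(t)|\le C\|w(t)\|_{L^2(M\setminus D)}$.

We have $\varphi_t^*\beta_j=\beta_j+dF_j(t)$, where $F_j(t)=\int_0^t\beta_j(w)\circ\varphi_s\,ds$. Compute $f^*\lambda-\lambda$ by Cartan's formula along both flows and subtract. The result is $dA+\sum_j(\int_0^\pi c_j\,dt)\beta_j=0$, where
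\[
A=\int_0^\pi\Big((\lambda(v)-\psi-h)\circ\varphi_t-(\lambda(u)-\psi)\circ\phi_t+\sum_jc_jF_j\Big)dt .
\]
Hence $\int_0^\pi c_j\,dt=0$ and $A$ is constant. On $\partial M$ the homotopy condition gives $A=-\int_0^\pi h\,dt$.

Put $\Lambda=\iint\lambda(w)$. From $\lambda(w)\mu=\lambda\wedge\iota_w\mu$ and Stokes' theorem,
\[
\Lambda=\int_0^\pi\!\!\int_{\partial M}h\lambda\,dt-\iint h=-A\,\mu(M)-\iint h .
\]
Integrating the definition of $A$ over $M$ gives
\[
A\,\mu(M)=\Lambda-\iint h+\sum_j\iint c_jF_j .
\]
Therefore $2\Lambda=-\sum_j\iint c_jF_j$. Since $\int_MF_j(t)\mu=\int_0^t\!\int_M\beta_j(w)\mu\,ds$, the estimate follows. Both of its sides are multiplied by $R^4$ when $g$ is multiplied by $R^2$.
\end{proof}

\subsection{Counting crossings}
A \emph{weight} is a function $n(r)$, smooth in $r^2$, such that
\[
0\le n(r)\le\tfrac32-\kappa\min(r^2,1)\qquad(r\ge0)
\]
for some $\kappa>0$. We associate with it
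\[
k_n(r)=\int_0^rn(s)\,s\,ds,\qquad m(r)=\tfrac32-\tfrac{\kappa}{36}\min(r^2,1).
\]

\begin{lemma}[Crossing inequality]\label{lem:cross}
If $z\in C^1([0,\pi],\CC)$ and $z(0)=z(\pi)$, then
\[
\oint_zk_n\,d\theta\ge-\frac12\int_0^\pi m(|z|)\,\big(\re(e^{it}\dot z)\big)^2dt .
\]
\end{lemma}

\begin{proof}
By Green's formula the left side is $\int_\CC n(|c|)\ind(z,c)\,dc$, where $\ind$ is the winding number. Write $e^{it}z(t)=\xi(t)+i\eta(t)$ and $V=-\dot\xi$, so that $\eta-V=\re(e^{it}\dot z)$.

For almost every $c=c_1+ic_2$, the curve $z_c(t)=e^{it}(z(t)-c)$ avoids $0$, has its endpoints off the imaginary axis, and meets that axis transversally. For the last property, fix $c_1$ and apply Sard's theorem to the function $(c_1\cos t-\xi(t))/\sin t$ on $(0,\pi)$. Let $N^+(c)$ and $N^-(c)$ count the counterclockwise and the clockwise crossings of the axis. The argument of $z_c$ increases by $2\pi\ind(z,c)+\pi$, so
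\[
N^+-N^-=2\ind(z,c)+1 .
\]
This number is odd. Hence $N^++N^-\ge1$, and therefore $\ind(z,c)\ge-N^-(c)$.

A crossing at time $t$ means that $c=e^{-it}(\xi(t)+is)$ with $s\in\R$. Then $z_c=i(\eta-s)$ and $\re\dot z_c=s-V$. The crossing is thus clockwise exactly when $s$ lies between $V$ and $\eta$. The map $(t,s)\mapsto c$ has Jacobian $|s-V|$. With $s_\tau=V+\tau(\eta-V)$, the area formula gives
\[
\int_\CC n\,N^-dc=\int_0^\pi(\eta-V)^2\int_0^1n(|\xi+is_\tau|)\,\tau\,d\tau\,dt .
\]
The inequality $|s_\tau|<|\eta|/2$ confines $1-\tau$ to an interval of the form $(a,3a)$. So it fails on a subset of $[0,1]$ of measure at least $1/3$. On that subset $|\xi+is_\tau|\ge|z|/2$, and the integral of $\tau$ is at least $1/18$. The inner integral is therefore at most $\frac34-\frac{\kappa}{72}\min(|z|^2,1)=\frac12m(|z|)$.
\end{proof}

Given a competitor, put $\alpha_t=\phi_t^{-1}\circ\varphi_t$. Outside the null set $\{\varphi_t^{-1}(o):0\le t\le\pi\}$, the loop $\alpha(a)\colon t\mapsto\alpha_t(a)$ is $C^1$, and $D\phi_t\,\dot\alpha_t=w\circ\varphi_t$. Let $\vartheta$ be a one-form which equals $j(r)\,d\theta$ on $D$, with $j$ continuous. Then $(\phi_t)_*\vartheta-\vartheta=-tj\,d\Omega$ is exact. Since $\varphi_t$ preserves $\mu$,
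\begin{equation}\label{eq:loops}
\iint\vartheta(w)=\int_M\Big(\oint_{\alpha(a)}\vartheta\Big)\mu(a).
\end{equation}

\begin{prop}\label{prop:key}
Let $n$ be a weight. Let $\bar r\ge0$ be a smooth function of $r$, equal to $r$ near $o$; if $D\ne M$, let it vanish near $\partial D$ and extend it by zero. Set
\begin{equation}\label{eq:H}
\xi_t=\bar r\cos\big(\theta+t(1-\Omega)\big),\qquad H_t=G_t-m(\bar r)\,(d\xi_t)^2 .
\end{equation}
Then every competitor satisfies
\[
\frac12\iint H_t(w,w)\le-\iint\big(k-k_n(\bar r)\big)\,d\theta(w).
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:cross} to $z(t)=(\bar re^{i\theta})(\alpha_t(a))$. For this loop, $|z|$ and $\re(e^{it}\dot z)$ are the values of $\bar r$ and $d\xi_t(w)$ at $\varphi_t(a)$. Integrating in $a$ and using \eqref{eq:loops}, we get
\[
\iint k_n(\bar r)\,d\theta(w)\ge-\frac12\iint m(\bar r)\,\big(d\xi_t(w)\big)^2 .
\]
It remains to combine this with Lemma \ref{lem:virial}.
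\end{proof}

\section{Building blocks for the vortex}\label{sec:blocks}

In view of Proposition \ref{prop:key} and Lemma \ref{lem:calabi}, we look for a vortex with $H_t>0$ and with $k-k_n$ a multiple of $I$.

\subsection{The core}
We first solve the Euclidean problem to infinite order. In this subsection a dot stands for $\partial_\theta=\xi\partial_\eta-\eta\partial_\xi$.

\begin{lemma}\label{lem:formal}
There are a singular chart with $J=1+O(r^\infty)$ and a smooth function $q_1$ such that
\[
\dot X\,dX+\dot Y\,dY=-\eta\,d\xi+r^6d\theta+dq_1+O(r^\infty).
\]
Moreover $q_1=\eta\,\xi^9A_1+\eta^3A_2$, with $A_1,A_2$ smooth and $A_2=O(r^3)$.
\end{lemma}

\begin{proof}
Write $\{F,F'\}=F_\xi F'_\eta-F_\eta F'_\xi$. We solve
\begin{equation}\label{eq:formal}
\{\dot X,X\}+\{\dot Y,Y\}=1+6r^4,\qquad\{X,Y\}=r^2
\end{equation}
in formal series $X=\sum X_d$, $Y=\sum Y_d$. Here $X_d$ is homogeneous of degree $4d+1$, odd in $\xi$ and even in $\eta$. The term $Y_d$ has degree $4d+3$ and the opposite parities. We start from $X_0=\xi$ and $Y_0=\xi^2\eta+\eta^3/3$.

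For $d\ge1$, the part of degree $4d$ of the first equation prescribes $\mathcal PX_d$ in terms of the earlier polynomials, where
\[
\mathcal PF=\{\dot F,\xi\}-\{\eta,F\}=2F_\xi+\eta F_{\xi\eta}-\xi F_{\eta\eta}.
\]
The prescribed value is even in both variables. Since
\[
\mathcal P(\xi^j\eta^l)=j(l+2)\,\xi^{j-1}\eta^l-l(l-1)\,\xi^{j+1}\eta^{l-2}
\]
and $j$ is odd, this is a triangular system with nonzero diagonal. It determines $X_d$. The part of degree $4d+2$ of the second equation then prescribes $\partial_\eta Y_d$, and determines $Y_d$. Borel's lemma gives smooth functions $X,Y$ with these Taylor series and these parities. They form a singular chart with $J=1+O(r^\infty)$.

The form $\varpi=\dot X\,dX+\dot Y\,dY+\eta\,d\xi-r^6d\theta$ is $O(r^5)$, and $d\varpi=O(r^\infty)$ by \eqref{eq:formal}. Let $q_1$ be its primitive along rays from the origin. Then $\varpi-dq_1=O(r^\infty)$, $q_1=O(r^6)$, and $q_1$ is odd in $\eta$. On the axis $\eta=0$, the $d\eta$-component of $\varpi$ is $\xi Y_\eta^2-\xi^5=O(\xi^9)$. Taylor's formula in $\eta$ gives the last claim.
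\end{proof}

\begin{lemma}\label{lem:core}
Suppose that for $0<r\le r_0$ we have $\bar r=r$ and
\begin{equation}\label{eq:entries}
g_{\xi\xi}=1+O_1(r^4),\qquad g_{\xi\eta}=O_1(r^4),\qquad g_{\eta\eta}=r^4+O_1(r^8).
\end{equation}
Suppose also that either $\Omega=1$, or $g$ is smooth in $\zeta$ and $\Omega=1+O(r^8)$. Then $H_t>0$ for $0<r\le r_0$ and $0\le t\le\pi$, provided that $r_0$ is small in terms of $\kappa$ and of these bounds.
\end{lemma}

\begin{proof}
The operator $\Lie_Z+1$ acts on the entries of $g$ as $\frac14r\partial_r+\frac32$. Replacing $Z_t$ by $Z$ and $\xi_t$ by $\xi$ changes the entries of $H_t$ by $O(r^8)$. Hence, in the coordinates $(\xi,\eta)$,
\[
H_t=\begin{pmatrix}\frac{\kappa}{36}r^2+O(r^4)&O(r^4)\\ O(r^4)&\frac52r^4+O(r^8)\end{pmatrix},
\]
which is positive for small $r>0$.
\end{proof}

\subsection{From the core to a slow rigid rotation}
Let $\Omega_0(r)>0$, and let $\sigma$ be a one-form with $\sigma(\partial_\theta)>0$. There is exactly one metric with area form $dI\wedge d\theta$ and $(\Omega_0\partial_\theta)^\flat=\sigma$, namely
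\begin{equation}\label{eq:metric}
g=\frac{\sigma^2+\Omega_0^2\,dI^2}{\Omega_0\,\sigma(\partial_\theta)} .
\end{equation}
We use this formula to join the core to the Euclidean plane.

\begin{prop}\label{prop:model}
For every sufficiently small $b>0$ there are smooth functions $\Omega_0(r)$, $\Gamma_0(r)$ and $q$ on $\CC$ such that \eqref{eq:metric}, with $\sigma=\Gamma_0\,d\theta+dq$, defines a metric on $\CC\setminus\{0\}$ with the following properties. Here $Z=I\partial_I$.
\begin{enumerate}
\item Near $0$ we have $\Omega_0=1$ and $\Gamma_0=\frac12r^2+r^6$, and $g$ extends to a smooth metric in a singular chart.
\item For large $r$ we have $q=0$, $\Gamma_0=2I\Omega_0$, and $g$ is the Euclidean metric $2I\,d\theta^2+dI^2/(2I)$. Moreover $Z^j(\Omega_0-b/4)\to0$ at infinity, for all $j\ge0$.
\item There is a weight $n$ with $\Gamma_0+Z\Gamma_0=k_n+bI$.
\item The form $H_t$ in \eqref{eq:H}, with $\Omega=\Omega_0$ and $\bar r=r$, is positive on $\CC\setminus\{0\}$ for $0\le t\le\pi$.
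\end{enumerate}
\end{prop}

\begin{proof}
\textbf{The circulation.} Fix a smooth, increasing, concave function $B$ on $[0,\infty)$ with $B(s)=s$ near $0$ and $B(s)=2s/(1+2s)$ for $s\ge1$. It is obtained by rounding the corner of the minimum of these two functions. Define
\[
\rho(r)=bI\int_0^1(1-\tau)\,B\big(15r^2\sqrt\tau/b\big)\,d\tau,\qquad\Gamma_0=\tfrac12r^2+\rho .
\]
Then $\rho$ is increasing and equals $r^6$ near $0$. Since $B(s)/s$ is nonincreasing, so is $\rho/r^6$. Since $(s\partial_s)^j(1-B)=O(1/s)$, we have
\begin{equation}\label{eq:far}
Z^j(\Gamma_0/I-b/2)=O(r^{-2})\qquad(r\to\infty,\ j\ge0).
\end{equation}
Finally $\partial_I^2(I\rho)=bB(15r^2/b)$. As $\Gamma_0+Z\Gamma_0=\partial_I(I\Gamma_0)$, the identity in (3) holds with
\[
n(r)=\tfrac32-br^2\big(1-B(15r^2/b)\big).
\]
The function $s(1-B(s))$ is comparable to $\min(s,1)$. So for small $b$, $n$ is a weight, with $\kappa$ a constant multiple of $b^2$.

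\smallskip
\textbf{Definition of $q$ and $\Omega_0$.} Let $\delta$ be small and $L$ large, depending on $b$. Put $\chi_L=\chi(L^{-1}\log r)$ and
\[
q=\chi(r/\delta)\,q_1-\tfrac12\chi_L\,\xi\eta,\qquad\Omega_0=\chi_L+(1-\chi_L)\frac{\Gamma_0}{2I}.
\]
Property (2) follows from \eqref{eq:metric} and \eqref{eq:far}. We now check $\sigma(\partial_\theta)>0$, (1) and (4) in three regions, using $\frac12r^2d\theta-\frac12d(\xi\eta)=-\eta\,d\xi$.

\smallskip
\textbf{The region $r\le2\delta$.} Here $\Omega_0=1$ and
\[
\sigma=-\eta\,d\xi+r^6d\theta+d\big(\chi(r/\delta)q_1\big)=\sigma_1\,d\xi+\sigma_2\,d\eta .
\]
Let $E=\eta^2+r^4\xi^2$, so that $\max(\eta^2,r^6)\le E\le r^2$ and $|r\partial_rE|\le6E$. The form of $q_1$ in Lemma \ref{lem:formal} gives, with constants independent of $\delta$,
\[
\sigma_1=-\eta\,(1+O_1(r^4)),\qquad\sigma_2=r^4\xi+E\,O_1(r^3).
\]
Hence $\sigma(\partial_\theta)=E\,(1+O_1(r^4))>0$. As $dI=r^2(\xi\,d\xi+\eta\,d\eta)$, the entries of $\sigma^2+dI^2$ are
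\begin{align*}
\sigma_1^2+r^4\xi^2&=E\,(1+O_1(r^4)),\\
\sigma_1\sigma_2+r^4\xi\eta&=E\,O_1(r^4),\\
\sigma_2^2+r^4\eta^2&=E\,(r^4+O_1(r^8)).
\end{align*}
This proves \eqref{eq:entries}, and Lemma \ref{lem:core} gives $H_t>0$ if $\delta$ is small.

The metric $dX^2+dY^2$ is also given by \eqref{eq:metric}, with $\Omega_0=1$, with $\dot X\,dX+\dot Y\,dY$ in place of $\sigma$, and with $J\,dI$ in place of $dI$. For $r<\delta$ these data differ from ours by $O(r^\infty)$, and near $0$ both denominators are at least $r^6/2$. Thus $g=dX^2+dY^2+O(r^\infty)$, and (1) follows from Lemma \ref{lem:chart}.

\smallskip
\textbf{The region $2\delta\le r\le e^L$.} Here $\Omega_0=1$, $\sigma=-\eta\,d\xi+\rho\,d\theta$ and $\sigma(\partial_\theta)=\eta^2+\rho>0$. We have
\[
g=d\xi^2+\rho\,d\theta^2+K\,dr^2,\qquad K=\frac{1-r^{-6}\rho\cos^2\theta}{r^{-4}\sin^2\theta+r^{-6}\rho}.
\]
Indeed, the contraction of this tensor with $\partial_\theta$ is $\sigma$, and its determinant in the coordinates $(r,\theta)$ is $\rho\cos^2\theta+K(r^2\sin^2\theta+\rho)=r^6$. Since $r^{-6}\rho\le1$ is nonincreasing, $K$ is nonnegative and nondecreasing in $r$. Therefore
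\[
H_t=(\tfrac32-m)\,d\xi^2+(\rho+Z\rho)\,d\theta^2+(\tfrac32K+ZK)\,dr^2\ge\min(\tfrac32-m,1)\,g>0 .
\]

\smallskip
\textbf{The region $r\ge e^L$.} Use the coordinates $(\tau,\theta)$ with $\tau=\log I$, so that $Z=\partial_\tau$. Let $o(1)$ denote terms that tend to zero uniformly as $L\to\infty$, with $b$ fixed. By \eqref{eq:far} we have $b/8\le\Omega_0\le1$, the first two derivatives of $\Omega_0$ are $o(1)$, and $\sigma/I=\frac b2d\theta+o(1)$ in $C^1$. So $\sigma(\partial_\theta)>0$, and
\[
\frac gI=\frac b{2\Omega_0}\,d\theta^2+\frac{2\Omega_0}b\,d\tau^2+o(1)\quad\text{in }C^1 .
\]
The coefficients of $g/I$ and of $Z_t$ thus have derivatives $o(1)$, whence $G_t=(2+o(1))g$. The entries of $(d\xi_t)^2$ are $O(r^2)=o(1)I$. Hence $H_t\ge g$ for large $L$.
\end{proof}

\section{Vortices in the Euclidean plane}\label{sec:flat}

We do not know whether the series of Lemma \ref{lem:formal} converge. We can, however, solve the Euclidean equation exactly if the period is required to be constant only to finite order.

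\begin{prop}\label{prop:flat}
For every integer $d\ge4$ there is a singular chart $\zeta\mapsto(x,y)$ with the following property. For all small $r_*$, the image $M$ of $\{r\le r_*\}$ has analytic boundary and carries a vortex for the Euclidean metric, with coordinate $\zeta$, $D=M$ and $\Omega=1+O(r^{2d})$. The field $u$ does not depend on $r_*$.
\end{prop}

\begin{proof}
\textbf{A steady solution.} Let $s_0(x)=x^2+\sum_{j=3}^da_jx^{2j}$. By the Cauchy--Kovalevskaya theorem, the system
\[
y_V=sQ,\qquad s_V=2VQ,\qquad W_V=-y_x,\qquad\text{where }Q=\frac{1+y_x^2}{1-sW_x},
\]
with data $(y,s,W)=(0,s_0,\frac12s_0s_0')$ on $V=0$, has a unique analytic solution near $(x,V)=(0,0)$. By uniqueness, $s$ is even and $y,W$ are odd under $(x,V)\mapsto(-x,-V)$. Writing $O(j)$ for terms of degree at least $j$, we have
\[
Q=1+O(4),\qquad s=x^2+V^2+O(6),\qquad y=x^2V+\tfrac13V^3+O(7).
\]
The map $(x,V)\mapsto(x,y)$ is a local homeomorphism, and $\mu=dx\wedge dy=sQ\,dx\wedge dV$.

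The form $W\,dx+V\,dy$ is closed. It has the same $dV$-component as $d(s^2/4)$ and agrees with it on $V=0$, so the two are equal. Thus $u=-V\partial_x+W\partial_y$, written in the Euclidean coordinates $(x,y)$, satisfies $\iota_u\mu=-d(s^2/4)$. Moreover
\[
du^\flat=(1+y_x^2+sQW_x)\,dx\wedge dV=Q\,dx\wedge dV=\mu/s .
\]
In the variables $(x,V)$, the field $u$ is the Hamiltonian field of $s/2$ for the area form $Q\,dx\wedge dV$. In particular it is smooth in these variables.

\smallskip
\textbf{The period.} The function $\mathcal A(c)=\int_{\{s\le c\}}Q\,dx\,dV$ is smooth in $c\ge0$, and $\mathcal A(c)=\pi c+O(c^3)$. The orbit $\{s=c\}$ has period $2\mathcal A'(c)$.

Comparing degrees in the system, we see that $a_j$ first enters $s$ through the term $a_jx^{2j}$, and enters $Q$ only in degrees larger than $2j$. So the coefficient of $c^j$ in $\mathcal A$ is $-\frac12a_j\int_0^{2\pi}\cos^{2j}\theta\,d\theta$ plus a function of the earlier coefficients. Choose $a_3,\dots,a_d$ successively so that $\mathcal A(c)=\pi c+O(c^{d+1})$. The angular frequency is then
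\[
\Omega=\pi/\mathcal A'(s)=1+O(s^d).
\]

\smallskip
\textbf{The coordinate $\zeta$.} Define $I=\frac1{2\pi}\int_0^sc\,\mathcal A'(c)\,dc$ and $r^2=2\sqrt I$. Then $r^2=s\,(1+O(s^d))$ is a smooth function of $s$. The Morse lemma gives an odd coordinate $\zeta'=x+iV+O(5)$ with $|\zeta'|=r$. In it $u=\varsigma\,\partial_{\theta'}$, where $\varsigma=1+O(r^4)$ is smooth and even. The function $F=\Omega/\varsigma-1$ has mean zero on each circle. Put
\[
\Theta(\zeta')=\frac1{2\pi}\int_0^{2\pi}t\,F(e^{it}\zeta')\,dt,\qquad\zeta=e^{i\Theta}\zeta' .
\]
Then $\partial_{\theta'}\Theta=F$, so $u=\Omega\,\partial_\theta$. The coordinate $\zeta=x+iV+O(5)$ is smooth and odd. The form $\mu$ is invariant under $u$ and gives $\{|\zeta|\le r\}$ the area $2\pi I$, so $\mu=dI\wedge d\theta$. Hence $(x,y)$ is a singular chart.

Since $du^\flat=(r^2/s)\,d\xi\wedge d\eta$, we have $u^\flat=\Gamma\,d\theta+dq$ with $\Gamma,q$ as in Definition \ref{def:vortex}. We take $Z=I\partial_I$. The boundary of $M$ is the image of a regular level curve of $s$ under a local analytic diffeomorphism, so it is analytic.
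\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start from a metric $g_0$, a smooth field $Z$ and an interior Euclidean disc $D$, with Cartesian coordinate $x$ centred in it, such that
\begin{equation}\label{eq:base}
\diverg Z=1,\quad\langle Z,\hat n\rangle\ge0,\quad\Lie_Zg_0+g_0\ge2c_0\,g_0,\quad Z=x/2\text{ on }D,
\end{equation}
where $c_0>0$. On the square, take the Euclidean metric, the given disc, and $Z=x/2$ everywhere. For the other surfaces use Lemma \ref{lem:base}.

After multiplying $g_0$ by a constant, $D=\{I_0\le3\}$ with $I_0=|x|^2/2$. Let $U=M\setminus\{I_0<1/2\}$. Below, $C$ depends only on these data and on $\chi$. We choose first $b$ small and then $R\ge1/b$ large.

\smallskip
\textbf{The vortex.} Put $I=R^2I_0$ on $D$. Together with the polar angle, this defines $\zeta$. Let $g$ be the metric of Proposition \ref{prop:model} on $D$, and $R^2g_0$ outside $D$. For large $R$ we have $g=R^2g_0$ and $q=0$ on $U$. Using the singular chart as the smooth chart at $o$, we obtain a smooth Riemannian surface. Set
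\[
\Omega=\chi(I_0)\Omega_0,\qquad\Gamma=\chi(I_0)\Gamma_0,\qquad\bar r=\chi(I_0)\,r .
\]
This defines a vortex. The map $f=\phi_\pi$ is smooth away from $o$. Near $o$ it is $\zeta\mapsto-\zeta$, that is, $(X,Y)\mapsto(-X,-Y)$. So $f$ is a smooth configuration supported in the interior of $D$, and it is joined to the identity by a smooth path of such configurations.

\smallskip
\textbf{Every Euler flow reaching $f$ is a competitor.} On the square each side is invariant, so the homotopy condition holds. On the other surfaces, $\alpha_t$ is a loop of homeomorphisms based at the identity, so the loop $\alpha(a)$ is central in $\pi_1(M,a)$. This group is free of rank at least two, hence $\alpha(a)$ is contractible in $M$. The fundamental group of each boundary circle injects into $\pi_1(M)$. For $a\in\partial M$, the loop $\alpha(a)$ is therefore contractible in $\partial M$.

\smallskip
\textbf{Positivity.} On $\{0<I_0\le1\}$ we have $H_t>0$ by Proposition \ref{prop:model}(4). On $U$ we measure norms with $g_0$. For large $R$, Proposition \ref{prop:model}(2) gives
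\[
\|\Omega\|_{C^2(U)}\le Cb,\qquad\|k\|_{C^1(U)}\le CbR^2,\qquad\|\bar r\|_{C^1(U)}\le CR^{1/2}.
\]
Hence $R^{-2}H_t=\Lie_Zg_0+g_0+O(b)$ on $U$. For small $b$ we conclude that
\begin{equation}\label{eq:pos}
H_t>0\text{ on }M\setminus\{o\},\qquad H_t\ge c_0\,g\text{ on }U .
\end{equation}

\smallskip
\textbf{The remainder.} Let $\vartheta=(k-k_n(\bar r))\,d\theta-b\lambda$. By Proposition \ref{prop:model}(3) it vanishes on $\{I_0\le1\}$, and by the bounds above $\|\vartheta\|_{C^1(U)}\le CbR^2$. We claim that for every $C^1$ loop
\[
\Big|\oint\vartheta\Big|\le CbR^2\ell^2,
\]
where $\ell$ is the $g_0$-length of the part of the loop in $U$. Fix a small $\ell_0>0$ depending only on the background data. If $\ell\ge\ell_0$, the claim follows from the bound on $|\vartheta|$. If $\ell<\ell_0$ and the loop meets the support of $\vartheta$, then the whole loop lies in $U$ and in one coordinate chart. Subtracting from $\vartheta$ its value at a point of the loop proves the claim.

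Suppose now that a competitor exists. The set $U$ is invariant under $\phi_t$, and $|\dot\alpha_t|\le C|w|\circ\varphi_t$ whenever $\alpha_t\in U$. By \eqref{eq:loops} and the Cauchy--Schwarz inequality,
\[
\Big|\iint\vartheta(w)\Big|\le Cb\iint_U|w|_g^2 .
\]

\smallskip
\textbf{Conclusion.} Proposition \ref{prop:key} and Lemma \ref{lem:calabi} give
\[
\frac12\iint H_t(w,w)\le-\iint\vartheta(w)-b\iint\lambda(w)\le Cb\iint_U|w|_g^2 .
\]
Choose $b$ with $Cb\le c_0/4$. Then \eqref{eq:pos} forces $w=0$. This is impossible, because $v$ is $C^1$ and $u$ is not.

Finally, the disc $D$ with its new smooth structure is identified with $(D,R^2g_0)$ by an area-preserving diffeomorphism equal to the identity near $\partial D$. We transport $g$ and $f$ by this map and undo the constant rescalings of the metric, which do not affect Euler flows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
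Take the vortex of Proposition \ref{prop:flat} with $d=\max(4,2N)$. Near the origin,
\[
r^{-1}\partial_r(k-I)=\tfrac32-r^2+O(r^4).
\]
Fix a weight $n$, with $\kappa=1/2$, which agrees with this function for small $r$. The metric $dx^2+dy^2$ is smooth in $\zeta$, and it satisfies \eqref{eq:entries} because of \eqref{eq:chart}. Let $\bar r=r$. By Lemma \ref{lem:core} we can choose $r_*$ so small that $H_t>0$ on $M\setminus\{o\}$ and $k-k_n=I$ on $M$. For a competitor, Proposition \ref{prop:key} and Lemma \ref{lem:calabi} would give
\[
\frac12\iint H_t(w,w)\le-\iint\lambda(w)=0,
\]
so that $v=u$. Hence there is no competitor.

It remains to exhibit the path. For $0\le\tau\le1$, the area-preserving map $\zeta\mapsto e^{i\pi(1+\tau(\Omega-1))}\zeta$ sends $(x,y)$ to $-(x,y)+O(r^{2d+1})$. By Lemma \ref{lem:chart}, these maps form a path of $C^N$ diffeomorphisms from $-\id$ to $\phi_\pi$. Precede it by a smooth path of configurations from $\id$ to $-\id$. By inserting full rotations, conjugated from a round disc, we arrange that the boundary trajectories are homotopic to those of $\phi_t$. An Euler flow homotopic to the resulting path with fixed endpoints would be a competitor.
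\end{proof}

\appendix
\section{Background metrics}\label{app}

\begin{lemma}\label{lem:base}
Every smooth compact connected oriented surface with nonempty boundary admits $g_0$, $Z$ and $D$ satisfying \eqref{eq:base}.
\end{lemma}

\begin{proof}
Let $h$ be smooth and $1$-periodic, with $h(x)=x/2$ near $0$ and $-\frac14\le h'\le\frac12$. In the Euclidean plane, the field $Z=(h(x),(1-h'(x))y)$ has divergence $1$, and
\[
\Lie_Zg_0+g_0=\begin{pmatrix}1+2h'&-h''y\\-h''y&3-2h'\end{pmatrix}
\]
is positive for small $|y|$. Take a thin tubular neighbourhood of $[0,j]\times\{0\}$, with $j$ a large integer. The field $Z$ points strictly outwards on its boundary, and still does so after a slight smoothing.

Around each integer point of the segment, let $I_0$ be half the squared distance to that point. There $Z=I_0\partial_{I_0}$ and
\[
g_0=\gamma(I_0)\,d\theta^2+\frac{dI_0^2}{\gamma(I_0)},\qquad\gamma(I_0)=2I_0 .
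\]
Replace $\gamma$ by a smooth, even, positive, convex function equal to $2|I_0|$ outside a short interval. This opens the point into a boundary circle $\{I_0=0\}$, on which $Z=0$. The area form is unchanged, and
\[
\Lie_Zg_0+g_0=(\gamma+I_0\gamma')\,d\theta^2+\Big(3-\frac{I_0\gamma'}\gamma\Big)\frac{dI_0^2}\gamma\ge g_0,
\]
because $0\le I_0\gamma'\le\gamma$. Two such circles can be glued by continuing the coordinates through $(I_0,\theta)\mapsto(-I_0,-\theta)$. This creates a handle on which $g_0$ and $Z$ are smooth. In this way we obtain any genus and any positive number of boundary circles. We take for $D$ a small disc around an unused integer point.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aly} J.~J. Aly. A uniqueness result for a simple force-free magnetic field submitted to a topological constraint. \emph{Astron. Astrophys.}, 429:15--18, 2005.
\bibitem{Arnold} V.~I. Arnold. Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits. \emph{Ann. Inst. Fourier}, 16:319--361, 1966.
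\bibitem{BMP} J.~Benn, G.~Misio{\l}ek, and S.~C. Preston. The exponential map of the group of area-preserving diffeomorphisms of a surface with boundary. arXiv:1611.09993.
\bibitem{Br89} Y.~Brenier. The least action principle and the related concept of generalized flows for incompressible perfect fluids. \emph{J. Amer. Math. Soc.}, 2:225--255, 1989.
\bibitem{Br99} Y.~Brenier. Homogeneous hydrostatic flows with convex velocity profiles. \emph{Nonlinearity}, 12:495--512, 1999.
\bibitem{Calabi} E.~Calabi. On the group of automorphisms of a symplectic manifold. In \emph{Problems in Analysis}, pages 1--26. Princeton Univ. Press, 1970.
\bibitem{DE} T.~D. Drivas and T.~M. Elgindi. Singularity formation in the incompressible Euler equation in finite and infinite time. arXiv:2203.17221.
\bibitem{DHM} T.~D. Drivas, P.~Heslin, and G.~Misio{\l}ek. Distance geometry and a hydrodynamical Hopf--Rinow criterion. arXiv:2610.03926.
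\bibitem{EM} D.~G. Ebin and J.~Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.}, 92:102--163, 1970.
\bibitem{EMP} D.~G. Ebin, G.~Misio{\l}ek, and S.~C. Preston. Singularities of the exponential map on the volume-preserving diffeomorphism group. \emph{Geom. Funct. Anal.}, 16:850--868, 2006.
\bibitem{Heslin} P.~Heslin. Two-point boundary value problems on diffeomorphism groups. arXiv:2110.12278.
\bibitem{KMS} B.~Khesin, G.~Misio{\l}ek, and A.~Shnirelman. Geometric hydrodynamics in open problems. \emph{Arch. Ration. Mech. Anal.}, 247, 2023. arXiv:2205.01143.
\bibitem{KS} R.~J. Knops and C.~A. Stuart. Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.}, 86:233--249, 1984.
\bibitem{MP} G.~Misio{\l}ek and S.~C. Preston. Fredholm properties of Riemannian exponential maps on diffeomorphism groups. \emph{Invent. Math.}, 179:191--227, 2010.
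\bibitem{Moser} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.}, 120:286--294, 1965.
\bibitem{NB} C.~S. Ng and A.~Bhattacharjee. Nonequilibrium and current sheet formation in line-tied magnetic fields. \emph{Phys. Plasmas}, 5:4028, 1998.
\bibitem{Parker} E.~N. Parker. Topological dissipation and the small-scale fields in turbulent gases. \emph{Astrophys. J.}, 174:499--510, 1972.
\bibitem{Preston} S.~C. Preston. Conjugate point criteria on the area-preserving diffeomorphism group. arXiv:2206.09537.
\bibitem{SZ} S.~Schiffer and M.~Zizza. On Shnirelman's inequality in 2D: Irreversible behavior and Euler--Lagrange variational formulation. arXiv:2609.31294.
\bibitem{Sh85} A.~Shnirelman. The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid. \emph{Mat. Sb.}, 128:82--109, 1985.
\bibitem{Sh94} A.~Shnirelman. Generalized fluid flows, their approximation and applications. \emph{Geom. Funct. Anal.}, 4:586--620, 1994.
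\bibitem{Sh05} A.~Shnirelman. Microglobal analysis of the Euler equations. \emph{J. Math. Fluid Mech.}, 7:S387--S396, 2005.
\bibitem{Smale} S.~Smale. Diffeomorphisms of the 2-sphere. \emph{Proc. Amer. Math. Soc.}, 10:621--626, 1959.
\bibitem{vB} A.~A. van Ballegooijen. Electric currents in the solar corona and the existence of magnetostatic equilibrium. \emph{Astrophys. J.}, 298:421--430, 1985.
\bibitem{ZHQB} Y.~Zhou, Y.-M. Huang, H.~Qin, and A.~Bhattacharjee. Constructing current singularity in a 3D line-tied plasma. arXiv:1705.03390.
\end{thebibliography}

\end{document}
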